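\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\fe}{\mathfrak e}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\spt}{spt}

\title[Isolated vortex knots and their stability]{Isolated vortex knots for the Gross--Pitaevskii equation and their stability under symmetric perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a superfluid can carry a vortex knot, with no other vortex present, for all time. For every $p\ge2$ and every sufficiently large $q$ we construct a finite energy travelling wave of the Gross--Pitaevskii equation in $\R^3$ whose entire vortex set lies in a thin tube around the $(p,q)$ torus knot or link, and which has degree one around this tube. The knot persists under perturbations with $q$-fold rotational symmetry: for an open set of such initial data, the vorticity and the energy stay concentrated along a copy of it at all times. Both results follow from an energy barrier around $p$ interacting helical filaments closed up into a large ring.
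\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Historical discussion}
The Gross--Pitaevskii equation
\begin{equation}\label{GP}
 i\partial_\tau u+\Delta u+\e^{-2}(1-|u|^2)u=0,\qquad (\tau,y)\in\R\times\R^3,
\end{equation}
is the basic model of a superfluid. The parameter $\e>0$ is the width of a vortex core, and can be set to $1$ by scaling. The flow conserves the energy
\[
 E_\e(u)=\int_{\R^3}\frac12|\nabla u|^2+\frac{(1-|u|^2)^2}{4\e^2}
\]
and the vertical momentum $P(u)$, which is formally $\frac12\int \operatorname{Im}(\bar u\,\partial_3u)$ and is defined in Section~\ref{sec:identities}. The Cauchy problem is globally well posed for data of finite energy \cite{Ge}. A travelling wave $U(y-c\tau e_3)$ solves
\begin{equation}\label{TW}
 \Delta U+\e^{-2}(1-|U|^2)U=ic\,\partial_3U .
\end{equation}

Kelvin \cite{Ke} proposed that a vortex filament tied in a torus knot can move steadily and stably through an ideal fluid. Kida \cite{Ki} found rigidly moving knots in the local induction approximation. In \eqref{GP}, however, vortex lines can reconnect and can radiate sound, so that a knot is not protected by any topological conservation law. The knots simulated by Proment, Onorato and Barenghi \cite{POB} break up into rings, and so do all those in the extensive study of Kleckner, Kauffman and Irvine \cite{KKI}. This raises two questions. Can a vortex knot travel on its own without change of shape? Is there a robust class of knotted initial data which never untie?

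Finite energy travelling waves were computed by Jones and Roberts \cite{JR}. Bethuel, Orlandi and Smets \cite{BOS} proved the existence of circular vortex rings, and general existence theories were developed in \cite{BGS,Ma,BR}. Ao, Huang, Liu and Wei \cite{AHLW} obtained waves with several coaxial rings. Waves with helical vortices were constructed by Chiron \cite{Ch} and, for several interacting helices, by D\'avila, del Pino, Medina and Rodiac \cite{DDMR}; these have infinite energy. On bounded time intervals knotted vortices are known to exist. Enciso and Peralta-Salas \cite{EP} realized arbitrary sequences of reconnections, and del Pino, Juneman, Musso and Wei \cite{DJMW} recently constructed solutions following any smooth binormal flow of embedded closed curves.

The interaction of nearly parallel filaments is described by the model of Klein, Majda and Damodaran \cite{KMD}. Its energy was connected with the Ginzburg--Landau energy by del Pino and Kowalczyk \cite{DK}, and was shown to be a $\Gamma$-limit in a straight cylinder by Contreras and Jerrard \cite{CJ}. Jerrard and Smets \cite{JSm} derived the dynamics. Kolokolnikov, Ticknor and Kevrekidis \cite{KTK} used the helical solutions of this model as a guide to toroidal knots and links, which they studied formally and numerically.

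In this paper we answer the first question affirmatively, and the second affirmatively within a class of symmetric data.

\subsection{Statement of the results}
Fix an integer $p\geq 2$ and put
\[
 \lambda=|\log\e|,\qquad \rho=\lambda^{-1/2}.
\]
A pair $(q,\e)\in\mathbb N\times(0,1)$ is \emph{admissible} if $\lambda^3\le q\le\lambda^4$. Every large $q$ belongs to an admissible pair. All limits are taken as $q\to\infty$ through admissible pairs.

With $(r,\varphi,y_3)$ the cylindrical coordinates, we use
\begin{equation}\label{coords}
 x=x_1+ix_2=(r-q)-iy_3,\qquad s=q\varphi .
\end{equation}
Let $\cE_q$ be the set of $u\in H^1_{\rm loc}(\R^3;\C)$ of finite energy which are invariant under rotation by $2\pi/q$ about the vertical axis. These maps are $2\pi$-periodic in $s$. Consider the helices
\begin{equation}\label{helix}
 f_j^*(s)=a\,e^{i(s+2\pi j)/p},\qquad a=p\sqrt{p-1},\qquad j\in\Z/p\Z .
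\end{equation}
The curves $x=\rho f_j^*(s)$ make up the set $\{x^p=(a\rho)^pe^{iq\varphi}\}$. This is the $(p,q)$ torus link, and it is a knot when $p$ and $q$ are coprime. Since $|f^*_j-f^*_k|\geq4$ for $j\neq k$, the set
\[
 \cN_\delta=\big\{\min_j|x-\rho f_j^*(s)|\le\delta\rho\big\},\qquad 0<\delta<1,
\]
is a tubular neighborhood of it.

\begin{theorem}\label{thm:exist}
For every admissible pair with $q$ sufficiently large, \eqref{TW} has a smooth solution $U\in\cE_q$ with the following properties.
\begin{enumerate}[label=\rm(\roman*)]
\item Its speed is $c=(1+o(1))\lambda/q$, and $E_\e(U)=(1+o(1))\,2\pi^2pq\lambda$.
\item There is $t=1+o(1)$ such that, for each $\delta\in(0,1)$ and all large $q$, we have $|U|\ge1-\delta$ on $\R^3\setminus t\cN_\delta$, and $U$ has degree one on each meridian of the boundary of $t\cN_\delta$.
\item If $p$ and $q$ are coprime, then $U^{-1}(0)$ contains a knot of genus at least $(p-1)(q-1)/2$.
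\end{enumerate}
\end{theorem}

For the stability statement we need a distance between the vorticity of a map and the knot. Let $Jv=\det\nabla_xv$. For a measure $\mu$ in the plane let $\|\mu\|$ be the supremum of $\int\xi\,d\mu$ over smooth $\xi$ with $|\nabla\xi|\le1$ and compact support in the open unit disc. Set
\begin{equation}\label{D}
 D(v)=\frac1\rho\int_0^{2\pi}\Big\|Jv(\cdot,s)-\pi\sum_j\delta_{\rho f_j^*(s)}\Big\|\,ds,\qquad d(u)=\inf_g D(u\circ g).
\end{equation}
The infimum is over the \emph{similarities} $g(y)=tRy+be_3$, where $R$ is a rotation about the vertical axis, $b\in\R$ and $|t-1|\le\kappa$. The constant $\kappa$, and the constant $\delta_0$ below, depend only on $p$ and are fixed in Section~\ref{sec:barrier}. Because of the factor $1/\rho$, a small value of $D$ locates each strand to within a small fraction of the distance between strands.

\begin{theorem}\label{thm:stable}
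The waves of Theorem~\ref{thm:exist} satisfy $d(U)=o(1)$. For every $\delta\in(0,\delta_0)$ there are $\eta>0$ and $q_0$ such that the following holds for all admissible pairs with $q\ge q_0$. Let $u$ solve \eqref{GP} with initial datum $u_0\in\cE_q$, where
\begin{equation}\label{data}
 d(u_0)<\delta_0,\qquad |E_\e(u_0)-E_\e(U)|+\frac\lambda q\,|P(u_0)-P(U)|\le\eta q .
\end{equation}
Then for every $\tau\in\R$ there is a similarity $g$ such that
\begin{equation}\label{stable}
 D(u(\tau)\circ g)\le\delta,\qquad E_\e\big(u(\tau)\circ g;\,\R^3\setminus\cN_\delta\big)\le\delta q\rho\lambda .
\end{equation}
\end{theorem}

\begin{remark}
The functionals $E_\e$, $P$ and $d$ are continuous on $U+H^1(\R^3)$. Hence \eqref{data} holds for every $q$-fold symmetric perturbation of $U$ which is small in $H^1$. To interpret the second bound in \eqref{stable}, recall that a vortex line has energy of order $\lambda$ per unit length. A symmetric family of vortex bridges between different strands would have total length of order $q\rho$, and hence energy of order $q\rho\lambda$.
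\end{remark}

\begin{remark}
The method requires $q$ to be large, so it does not cover the trefoil. We locate the zero set of $U$ within a knotted tube, but do not prove that it is a smooth curve. In Theorem~\ref{thm:stable} the threshold $q_0$ depends on $\delta$, and nothing is claimed for perturbations which break the $q$-fold symmetry.
\end{remark}

\subsection{Idea of the proof}
If $s$ is read as time, \eqref{helix} is a uniformly rotating polygon for the logarithmic $p$-body problem. Its strands are permuted cyclically after one period, and among such configurations it minimizes the energy of nearly parallel filaments. Following the principle of Kohn and Sternberg \cite{KS}, we turn this into an energy barrier for \eqref{GP}.

Since $q\gg\lambda$, one period of the solid torus $\{|x|\le1\}$ may be treated as a straight cylinder, where the lower bound of \cite{CJ} applies. Three difficulties remain. First, a ring can lower its energy by shrinking. We prevent this by a penalty on the momentum whose slope is comparable to the expected speed. Second, the energy outside the solid torus diverges like $\log q$ per period, and it is needed up to $o(1)$. We minimize in the exterior, show that the minimizer has no vortices there, and compare it with the Biot--Savart field of a circle. Third, the compactness in \cite{CJ} is local and does not control $D$. We upgrade it by an equicontinuity estimate in $s$.

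The result is Proposition~\ref{prop:barrier}. Minimizing inside the barrier gives Theorem~\ref{thm:exist}, and the conservation laws give Theorem~\ref{thm:stable}.

\subsection{Notation}
We write $B_R$ for the open disc of radius $R$ about the origin of the $x$-plane, and $T_R=\{|x|\le R\}\subset\R^3$. The current is $j(u)=\operatorname{Im}(\bar u\nabla u)$, and $(\cdot,\cdot)$ is the real inner product on $\C$. The energy on a set $A$ is $E_\e(u;A)$, and
\[
 e^x_\e(v)=\tfrac12|\nabla_xv|^2+\tfrac1{4\e^2}(1-|v|^2)^2 .
\]
The Euclidean metric is $dx^2+(r/q)^2ds^2$. Thus for $v\in\cE_q$ and a $q$-fold symmetric set $A\subset T_4$,
\begin{equation}\label{flat}
 \frac1qE_\e(v;A)=\big(1+O(q^{-1})\big)\int_{A\cap\{0<s<2\pi\}}e^x_\e(v)+\tfrac12|\partial_sv|^2\,dx\,ds .
\end{equation}
We fix smooth radial cutoffs $\chi_0,\chi_1,\chi_3$ in the $x$-plane. They equal $1$ on $B_{1/2},B_1,B_3$ and have compact support in $B_1,B_2,B_4$, respectively. Constants $C$ depend only on $p$ unless otherwise indicated. For admissible pairs $\log q$ is comparable to $\log\lambda$, $\lambda^2/q\to0$, and $\e^\alpha q^k\to0$ for all $\alpha,k>0$.

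\subsection{Outline of the paper}
Section~\ref{sec:prelim} contains the quoted results, the minimality of the helices and some integral identities. The energy barrier is established in Section~\ref{sec:barrier}. Theorems~\ref{thm:exist} and \ref{thm:stable} are proved in Sections~\ref{sec:exist} and \ref{sec:stable}.

\section{The reduced energy and integral identities}\label{sec:prelim}

\subsection{Three results on the Ginzburg--Landau energy}
For $f=(f_1,\dots,f_p)\in H^1((0,S);\C^p)$ set
\[
 G_S(f)=\pi\int_0^S\Big(\frac12\sum_j|f_j'|^2-\sum_{j\ne k}\log|f_j-f_k|\Big)ds .
\]
Let $\varrho(|x|)x/|x|$ be the radial planar vortex of degree one with $\e=1$. Its energy in $B_R$ is $\pi\log R+\gamma+o(1)$, where $\gamma$ is the constant of Bethuel, Brezis and H\'elein \cite{BBH,Mi}.

\begin{theorem}[Contreras--Jerrard {\cite[Theorem 3(a)]{CJ}}]\label{thm:CJ}
Fix $R,S>0$, put $h=|\log\e|^{-1/2}$, and define
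\[
 G_\e(v)=\int_0^S\!\!\int_{B_R}\Big(e^x_\e(v)+\tfrac12|\partial_sv|^2\Big)-S\big(\pi p|\log\e|+\pi p(p-1)|\log h|+\gamma_R\big),
\]
where $\gamma_R$ is a constant depending on $p$ and $R$, with $\gamma_1=p\gamma$. Suppose that $\e\to0$, that $G_\e(v_\e)$ is bounded above, and that
\[
 \int_0^S\|Jv_\e(\cdot,s)-\pi p\,\delta_{\{0\}}\|_{W^{-1,1}(B_R)}\,ds=O(h).
\]
Then there is $f\in H^1((0,S);\C^p)$ such that, along a subsequence, the $x$-Jacobians of $v_\e(hx,s)$ converge to $\pi\sum_j\delta_{f_j(s)}\otimes ds$ in $W^{-1,1}(B_A\times(0,S))$ for every $A$, and $G_S(f)\le\liminf G_\e(v_\e)$.
\end{theorem}

\begin{theorem}[Jerrard--Soner {\cite[Theorem 2.1]{JS}}]\label{thm:JS}
Let $\xi$ be a compactly supported Lipschitz function in the plane, let $w$ be $H^1$ near $\spt\xi$, and put $\mu=|\log\e|^{-1}\int_{\spt\xi}e^x_\e(w)$. For every $\nu\in(1,2]$,
\[
 \Big|\int\xi\,Jw\Big|\le\pi\Big\lfloor\frac{\nu\mu}{\pi}\Big\rfloor\|\xi\|_\infty+C\e^{\frac{\nu-1}{12\nu}}\|\xi\|_{C^{0,1}}(1+\mu)(1+|\spt\xi|),
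\]
where $C$ is an absolute constant.
\end{theorem}

We take $\nu=2$ except in one place. The first term is then at most $2\mu\|\xi\|_\infty$, and in our applications the second is smaller than any power of $1/q$.

\begin{theorem}[Bethuel--Orlandi--Smets {\cite[Theorem 2]{BOS}}]\label{thm:BOS}
For all $M,\sigma>0$ there are $\eta_0,\e_0>0$ with the following property. Let $\e\le\e_0$ and $\sqrt\e\le R\le 1/(1+M)$. Let $w$ solve
\[
 \Delta w+\e^{-2}(1-|w|^2)w=i|\log\e|\,Z\cdot\nabla w
\]
in a ball $B(y,2R)\subset\R^3$, where $\operatorname{div}Z=0$ and $|Z|,|\nabla Z|\le M$. If $E_\e(w;B(y,R))\le\eta_0R|\log\e|$, then $|w(y)|\ge1-\sigma$.
\end{theorem}

\subsection{Minimality of the helices}
The next lemma is the logarithmic version of the fact that circles minimize the action among choreographies \cite{BT}.

\begin{lemma}\label{lem:helix}
Let $F\in H^1(\R/2\pi p\Z;\C)$ and $f_j(s)=F(s+2\pi j)$. Then $G_{2\pi}(f)\ge G_{2\pi}(f^*)$. Equality holds only if $F(s)=m+ae^{\pm i(s+s_1)/p}$ for some $m\in\C$ and $s_1\in\R$.
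\end{lemma}
\begin{proof}
Write $F=\sum c_ne^{ins/p}$, and let $\langle\cdot\rangle$ be the average over a period. Put $M^2=\langle|F'|^2\rangle=p^{-2}\sum n^2|c_n|^2$. For $1\le k\le p-1$,
\[
 \big\langle|F(\cdot+2\pi k)-F|^2\big\rangle=4\sum_n\sin^2(\pi nk/p)|c_n|^2\le4\sin^2(\pi k/p)\,p^2M^2 ,
\]
with equality only if $c_n=0$ for $|n|\ge2$. Jensen's inequality and the identity $\prod_k2\sin(\pi k/p)=p$ give
\[
 G_{2\pi}(f)\ge2\pi^2p\Big(\tfrac12M^2-(p-1)\log(pM)-\log p\Big).
\]
The right side is smallest exactly when $M^2=p-1$, and $f^*$ attains this value. Equality in Jensen's inequality makes $|F(\cdot+2\pi k)-F|$ constant, which forces $c_1c_{-1}=0$.
\end{proof}

\subsection{Momentum and flux identities}\label{sec:identities}
Let $\chi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
\[
 W_L=\curl\big(\tfrac12\chi(|y|/L)\,r^2\nabla\varphi\big),\qquad P_L(u)=\frac12\int_{\R^3}j(u)\cdot W_L .
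\]
The field $W_L$ is smooth, compactly supported and divergence free. It equals $e_3$ for $|y|\le L$, and $|W_L|+L|\nabla W_L|\le C$.

A map of finite energy is a unimodular constant times $1+w_1+iw_2$, with $w_1,w_2\in L^6$ real \cite{Ge}. Since $2w_1=(|u|^2-1)-w_1^2-w_2^2\in L^2+L^3$, we have $w_1\in L^4$. Moreover
\[
 j(u)=\nabla\big(w_2-w_1w_2-\tfrac13w_2^3\big)+(|u|^2-1-w_1^2)\nabla w_2,
\]
and the last term is integrable. We can therefore define
\[
 P(u)=\lim_{L\to\infty}P_L(u)=\frac12\int(|u|^2-1-w_1^2)\,\partial_3w_2 .
\]
This quantity is invariant under translations and under rotations about the vertical axis. For a solution of \eqref{GP}, the local conservation law for the current gives
\[
 \Big|\frac d{d\tau}P_L(u)\Big|=\Big|\sum_{k,l}\int\partial_kW_L^l\,(\partial_ku,\partial_lu)\Big|\le \frac CLE_\e(u).
\]
Hence $P$ is conserved.

For $v\in\cE_q$ and a compactly supported Lipschitz function $\beta(x)$ vanishing near the axis, integration by parts gives
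\begin{equation}\label{ibp}
 \int_{\R^3}j(v)\cdot\curl(\beta\nabla\varphi)=2\int_0^{2\pi}\!\!\int\beta\,Jv\,dx\,ds .
\end{equation}

\begin{lemma}\label{lem:flux}
Let $v\in\cE_q$ satisfy $E_\e(v)\le Cq\lambda$. Suppose that $v$ is smooth with $|v|\ge\frac12$ on $\{|x|\ge3\}$, and let $n$ be its degree on the circles $|x|=3$.
\begin{enumerate}[label=\rm(\roman*)]
\item $\int_0^{2\pi}\big|\int\chi_3Jv\,dx-\pi n\big|\,ds\le C\e\lambda$.
\item If a smooth field $A$ vanishes on $T_3$, and $|A|+|y||\nabla A|=O(|y|^{-2})$ at infinity, then $\big|\int j(v)\cdot\curl A\big|\le C\e q\lambda\|\curl A\|_\infty$.
\item $P_L(v)=\pi^2nq^2+O(q\lambda)$, uniformly in $L\ge5q$.
\end{enumerate}
\end{lemma}
\begin{proof}
On $\{|x|\geq3\}$ the field $\tilde\jmath=j(v)/|v|^2$ is curl free and square integrable. Also $|j(v)-\tilde\jmath|\le2\big|1-|v|^2\big||\nabla v|$, which is at most $C\e$ times the energy density. In each slice, $2\int\chi_3Jv=-\int\nabla^\perp\chi_3\cdot j(v)$ and $-\int\nabla^\perp\chi_3\cdot\tilde\jmath=2\pi n$. This gives (i). Part (ii) follows from $\int\tilde\jmath\cdot\curl A=0$.

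For (iii), write $\frac12\chi(|y|/L)r^2$ as $\frac12q^2\chi_3+\frac12(r^2-q^2)\chi_3$ plus a function vanishing on $T_3$. By \eqref{ibp} and (i), the first term contributes $\pi^2nq^2+o(1)$. The second contributes $O(q\lambda)$, since $|r^2-q^2|\le Cq$ on $T_4$ and $|Jv|\le e^x_\e(v)$. The third contributes $o(1)$ by (ii).
\end{proof}

\section{The energy barrier}\label{sec:barrier}

Set $P_0=\pi^2pq^2$ and $N(z)=\sqrt{1+z^2}$, and define
\begin{equation}\label{F}
 \mathcal F_L(u)=E_\e(u)+\frac{2\lambda}qN\big(P_L(u)-P_0\big).
\end{equation}
We write $\mathcal F$ for the same functional with $P$ in place of $P_L$. The energy of the knot per period will turn out to be
\begin{gather*}
 \fe=2\pi(\Gamma+p\gamma)+G_{2\pi}(f^*)+2\pi^2p^2\Theta,\\
 \text{where}\qquad\Gamma=\pi p\lambda+\pi p(p-1)|\log\rho|,\qquad\Theta=\log(8q)-2 .
\end{gather*}
In particular $\fe=2\pi^2p\lambda+O(\log\lambda)$.

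In this section we study sequences of admissible pairs with $q\to\infty$, together with numbers $L,t$ and maps $v\in\cE_q$ such that
\begin{equation}\label{H}
 L\ge10q,\qquad|t-1|\le\kappa,\qquad D(v)\le\delta_0,\qquad\mathcal F_L\big(v(\cdot/t)\big)\le q\big(\fe+o(1)\big).
\end{equation}
The index of the sequence is suppressed. With $\e'=\e/t$, scaling gives
\begin{equation}\label{scaling}
 \mathcal F_L\big(v(\cdot/t)\big)=tE_{\e'}(v)+\frac{2\lambda}qN\big(t^2P_{L/t}(v)-P_0\big).
\end{equation}
We call $v$ \emph{reversible} if $v(y_1,-y_2,-y_3)=\overline{v(y)}$, that is, if $v(\bar x,-s)=\overline{v(x,s)}$.

\begin{proposition}\label{prop:barrier}
There are $\kappa,\delta_0\in(0,\frac14)$, depending only on $p$, such that \eqref{H} implies the following. We have $t\to1$, and along a subsequence there are similarities $g$, with ratios tending to $1$, such that
\begin{equation}\label{barrier}
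 D(v\circ g)\to0,\qquad E_\e(v\circ g;\R^3\setminus\cN_\delta)=O(q\log\lambda)\quad\text{for every }\delta\in(0,1).
\end{equation}
If the maps $v$ are reversible, then $g$ can be taken to be a dilation. If $D(v)\to0$, then $g$ can be taken to be the identity.
\end{proposition}

The proof is completed in Section~\ref{sec:interior}. We first show that \eqref{H} can be satisfied.

\subsection{A comparison map}
Let $\mathbf B=\curl(\Psi\nabla\varphi)$ be the Biot--Savart field of the circle $\{x=0\}$ with circulation $2\pi$. Off the circle $\mathbf B=\nabla\vartheta$, where $\vartheta$ is defined modulo $2\pi$ and is odd in $x_2$. The classical expansion of the stream function of a circular vortex \cite[\S\S161--163]{La} gives, in $C^1(\{1\le|x|\le4\})$,
\begin{equation}\label{BS}
 \Psi=q(\Theta-\log|x|)+O(\log q),\qquad\vartheta=\arg x+O(q^{-1}\log q).
\end{equation}
At infinity, $\Psi\nabla\varphi$ decays like $|y|^{-2}$. Define the Lipschitz function
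\[
 \alpha=q\Theta\quad\text{on }T_1,\qquad\alpha=\chi_1\,q(\Theta-\log|x|)+(1-\chi_1)\Psi\quad\text{outside }T_1,
\]
and set $\widetilde{\mathbf B}=\curl(\alpha\nabla\varphi)$. This field vanishes in $T_1$, equals $\mathbf B$ outside $T_2$, and equals $\mathbf B+O(q^{-1}\log q)$ in between. Since $\curl\mathbf B$ is carried by the circle, integration by parts gives $\int\widetilde{\mathbf B}\cdot\mathbf B=4\pi^2q\Theta$. Therefore
\begin{equation}\label{outer}
 \frac1{2q}\int_{\R^3}|\widetilde{\mathbf B}|^2=2\pi^2\Theta+o(1),\qquad\frac1{2q}\int_{\R^3\setminus T_1}|\mathbf B|^2=2\pi^2\Theta+o(1).
\end{equation}

\begin{lemma}\label{lem:test}
There is a reversible $v^0\in\cE_q$ with $D(v^0)=o(1)$ and $\mathcal F_L(v^0)=q(\fe+o(1))$, uniformly in $L\ge10q$.
\end{lemma}
\begin{proof}
Let $\varrho_\e(z)=\min\{1,\varrho(|z|/\e)/\varrho(\e^{-1/2})\}$ and $z_j=x-\rho f_j^*(s)$. Note that $\prod_jz_j=x^p-(a\rho)^pe^{is}$. Define
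\[
 v^0=\begin{cases}\displaystyle\prod_j\varrho_\e(z_j)\frac{z_j}{|z_j|}&\text{in }T_1,\\[2ex]
 \exp i\Big(p\vartheta+\chi_1\big[p(\arg x-\vartheta)+\arg\big(1-(a\rho/x)^pe^{is}\big)\big]\Big)&\text{outside }T_1.\end{cases}
\]
This map is continuous and reversible. In each slice its current differs from the gradient of its phase only on $p$ discs of radius $\sqrt\e$, and by $O(\sqrt\e)$ in $L^1$. Hence $D(v^0)\le C\sqrt\e/\rho$.

In each slice, each of these discs carries energy $\frac\pi2\lambda+\gamma+o(1)$. On the rest of $B_1$ the slice energy is $\frac12\int|\nabla\sum_j\log|z_j||^2$. By Green's formula this equals
\[
 \frac\pi2p\lambda-\pi\sum_{j\ne k}\log|\rho f_j^*-\rho f_k^*|+o(1).
\]
Next, $\partial_sz_j=-\rho f_j^{*\prime}$. The logarithmically divergent part of $\int_{B_1}|\partial_sv^0|^2$ comes from the annuli $\e\le|z_j|\le\rho$, and
\[
 \int_{B_1}|\partial_sv^0|^2dx=\rho^2\Big(\pi\lambda\sum_j|f_j^{*\prime}|^2+O(\log\lambda)\Big)=\pi\sum_j|f_j^{*\prime}|^2+o(1).
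\]
By \eqref{flat}, $q^{-1}E_\e(v^0;T_1)=2\pi(\Gamma+p\gamma)+G_{2\pi}(f^*)+o(1)$. By \eqref{BS} and \eqref{outer}, the exterior contributes $2\pi^2p^2\Theta+o(1)$. Finally, Lemma~\ref{lem:flux}(iii) shows that the penalty in \eqref{F} is $O(\lambda^2)=o(q)$.
\end{proof}

\subsection{A lower bound in the tube}

\begin{lemma}\label{lem:coarse}
Let $q$ be large, let $v\in\cE_q$ satisfy $D(v)\le1$, and let $\tilde\e\in[\e/2,4\e]$. For every interval $I$ with $\pi\le|I|\le2\pi$,
\[
 \int_I\int_{B_{1/4}}e^x_{\tilde\e}(v)+\tfrac18|\partial_sv|^2\ \ge\ |I|\,\Gamma-C .
\]
\end{lemma}
\begin{proof}
Write $I=(s_0,s_0+4\pi b)$, so that $\frac14\le b\le\frac12$, and put $w(x,s)=v(x,s_0+bs)$ on $B_{1/4}\times(0,4\pi)$. Since $D(v)\le1$, the map $w$ satisfies the Jacobian hypothesis of Theorem~\ref{thm:CJ}. The left side above is at least $b$ times the energy of $w$. If the lemma failed, we would thus have a sequence with $G_{\tilde\e}(w)\to-\infty$. Theorem~\ref{thm:CJ} would then give $f\in H^1$ with $G_{4\pi}(f)=-\infty$, which is impossible because $f$ is bounded.
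\end{proof}

Together with \eqref{flat} this gives
\begin{equation}\label{coarse}
 q^{-1}E_{\tilde\e}(v;T_{1/4})\ge2\pi^2p\lambda-C .
\end{equation}

\subsection{The exterior of the tube}

\begin{lemma}\label{lem:ext}
If $\kappa$ is small enough, depending only on $p$, then \eqref{H} with $\delta_0\le1$ implies
\begin{gather}
 |t-1|\le C\lambda^{-1}\log\lambda,\qquad q^{-1}E_{\e'}(v)\le2\pi^2p\lambda+C\log\lambda,\label{ext1}\\
 \int_0^{2\pi}\Big|\int\chi_0Jv\,dx-\pi p\Big|\,ds\le C\lambda^{-1}\log\lambda,\label{ext2}\\
 \int_0^{2\pi}\!\!\int_{B_1}e^x_{\e'}(v)+\tfrac12|\partial_sv|^2\le2\pi(\Gamma+\pi p\log t+p\gamma)+G_{2\pi}(f^*)+o(1).\label{ext3}
\end{gather}
Suppose in addition that
\begin{equation}\label{extPDE}
 \Delta v+\e'^{-2}(1-|v|^2)v=ic'\,W_{L/t}\cdot\nabla v\quad\text{outside }T_1,\qquad|c'|\le3\lambda/q .
\end{equation}
Then for each $\sigma>0$ and all large $q$ we have $|v|\ge1-\sigma$ on $\{|x|\ge3\}$, and $v$ has degree $p$ on the circles $|x|=3$.
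\end{lemma}

\begin{proof}
\emph{Step 1: reduction to \eqref{extPDE}.} The second inequality in \eqref{ext1} follows from the first, \eqref{H} and \eqref{scaling}. The remaining claims in \eqref{ext1}--\eqref{ext3} involve only $t$ and the restriction of $v$ to $T_1$. We may therefore replace $v$ by a minimizer of \eqref{scaling} among the maps in $\cE_q$ which agree with $v$ on $T_1$. A minimizer exists because $P_{L/t}$ is continuous under weak convergence in $H^1_{\rm loc}$. It satisfies \eqref{H}. Since $|N'|\le1$ it also satisfies \eqref{extPDE}, and so it is smooth outside $T_1$.

\emph{Step 2: no exterior vortices.} Put $X=q^{-1}E_{\e'}(v;\R^3\setminus T_{1/4})$. By \eqref{H}, \eqref{scaling} and \eqref{coarse},
\begin{equation}\label{X}
 X\le C\big(|t-1|\lambda+\log\lambda\big).
\end{equation}
Let $y$ be a point with $|x|\ge3$. We apply Theorem~\ref{thm:BOS} with an absolute constant $M\ge7$ and $R=1/(1+M)$.

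If $r(y)\ge q/2$, the $q$ rotated copies of $B(y,R)$ are disjoint, so $E_{\e'}(v;B(y,R))\le X$. If $r(y)\le q/2$, we use instead the map $v(y+q\,\cdot)$ on $B(0,2R)$. It solves the equation with parameter $\e'/q$ and a drift whose Lipschitz norm is at most $C\lambda$, and its energy is at most $X$. In both cases \eqref{X} and Theorem~\ref{thm:BOS} give $|v(y)|\ge\frac12$, provided $\kappa$ is small and $q$ is large.

Let $n$ be the degree on $|x|=3$. Lemma~\ref{lem:flux}(i), and Theorem~\ref{thm:JS} applied to $\chi_3-\chi_0$ in each slice, give
\begin{equation}\label{deg}
 \int_0^{2\pi}\Big|\int\chi_0Jv\,dx-\pi n\Big|\,ds\le C(X+1)/\lambda .
\end{equation}
Since $D(v)\le1$, the same integral with $p$ in place of $n$ is $O(\rho)$. Hence $|n-p|\le C\kappa+o(1)$, and $n=p$ when $\kappa$ is small. This fixes $\kappa$.

\emph{Step 3: the radius.} By Lemma~\ref{lem:flux}(iii), $t^2P_{L/t}(v)-P_0=(t^2-1)P_0+O(q\lambda)$. Thus \eqref{H} yields
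\begin{equation}\label{radius}
 \frac tqE_{\e'}(v)+2\pi^2p\lambda|t^2-1|\le\fe+o(1).
\end{equation}
Insert \eqref{coarse}, and use $|t^2-1|-|t-1|=t|t-1|$. This gives $\lambda|t-1|\le C\log\lambda$, which proves \eqref{ext1}. Now \eqref{X} improves to $X\le C\log\lambda$. Hence \eqref{deg} gives \eqref{ext2}, and Step 2 applies with any $\sigma>0$.

For large $q$ we also have
\[
 \fe-t(\fe+2\pi^2p\log t)\le|t-1|\big(2\pi^2p\lambda+C\log\lambda\big)\le2\pi^2p\lambda|t^2-1| .
\]
So \eqref{radius} implies
\begin{equation}\label{sharp}
 q^{-1}E_{\e'}(v)\le\fe+2\pi^2p\log t+o(1).
\end{equation}

\emph{Step 4: the exterior energy.} Since $|j(v)|\le|v||\nabla v|$,
\begin{equation}\label{dual}
 E_{\e'}(v;\R^3\setminus T_1)\ge p\int j(v)\cdot\widetilde{\mathbf B}-\frac{p^2}2\int|v|^2|\widetilde{\mathbf B}|^2 .
\end{equation}
Replacing $|v|^2$ by $1$ in the last integral costs at most $C\e E_{\e'}(v)^{1/2}\|\widetilde{\mathbf B}\|_{L^4}^2=o(1)$. For the first integral we write
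\[
 \alpha=q\Theta\chi_3+(\alpha-q\Theta)\chi_3+(1-\chi_3)\alpha .
\]
By \eqref{ibp} and Lemma~\ref{lem:flux}, the first and third terms contribute $4\pi^2pq\Theta+o(1)$. The second is supported in $\{1\le|x|\le4\}$ and has $C^{0,1}$ norm $O(q)$, by \eqref{BS}. By Theorem~\ref{thm:JS} it contributes $O(q(X+1)/\lambda)=o(q)$. Now \eqref{dual} and \eqref{outer} give
\[
 q^{-1}E_{\e'}(v;\R^3\setminus T_1)\ge2\pi^2p^2\Theta-o(1).
\]
Subtracting this from \eqref{sharp} and using \eqref{flat}, we obtain \eqref{ext3}.
\end{proof}

\subsection{The interior of the tube}\label{sec:interior}

\begin{proof}[Proof of Proposition~\ref{prop:barrier}]
We know from \eqref{ext1} that $t\to1$.

\emph{Step 1: the limiting filaments.} We have $|\log\e'|=\lambda+\log t$, so $|\log\e'|^{-1/2}/\rho\to1$. By \eqref{ext3}, Theorem~\ref{thm:CJ} applies on $B_1\times(0,4\pi)$, that is, on two periods. Along a subsequence, the Jacobians of $v(\rho x,s)$ converge to $\pi\sum\delta_{f_j(s)}\otimes ds$, and
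\begin{equation}\label{Gf}
 G_{4\pi}(f)\le2G_{2\pi}(f^*).
\end{equation}

Let $\omega(s)$ be the minimum of $\sum_j|f_j(s)-f^*_{\varsigma(j)}(s)|$ over all permutations $\varsigma$. Test the bound $D(v)\le\delta_0$ with functions $\rho\phi(x/\rho,s)$, where $|\nabla_x\phi|\le1$, and pass to the limit. By Kantorovich duality, $\int_0^{4\pi}\omega\le\delta_0$. In particular $\sup|f|\le C(1+\|f'\|_{L^2})$. Then \eqref{Gf} gives $\|f'\|_{L^2}^2\le C+C\log(1+\|f'\|_{L^2})$, so $\|f'\|_{L^2}\le C$ with $C$ independent of $\delta_0$. Thus $\omega$ is uniformly H\"older continuous with exponent $\frac12$, and $\sup\omega\le C\delta_0^{1/3}$. We fix $\delta_0$ so that $\sup\omega<1$.

The helices are at distance at least $4$ from each other. Hence, after relabelling, $|f_j-f_j^*|<1$ for all $j$ and $s$. The limit measure is $2\pi$-periodic, so $f_j(s+2\pi)=f_{j+1}(s)$. Therefore $f_j(s)=F(s+2\pi j)$ for some $F\in H^1(\R/2\pi p\Z)$ with $|F-f_0^*|<1$. By \eqref{Gf} and Lemma~\ref{lem:helix},
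\begin{equation}\label{limit}
 f_j(s)=m+f_j^*(s+s_1)\qquad\text{for some }m\in\C,\ s_1\in\R .
\end{equation}
The opposite sign in Lemma~\ref{lem:helix} is excluded because $|F-f_0^*|<1$.

If the maps $v$ are reversible, then $F(-s)=\overline{F(s)}$. In that case $m$ is real and we may take $s_1=0$. If $D(v)\to0$, then $f=f^*$.

\emph{Step 2: convergence on most slices.} Fix $\phi\in C_c^\infty(\R^2)$ and put
\[
 b(s)=\int\phi(x/\rho)Jv(x,s)\,dx,\qquad b_\infty(s)=\pi\sum_j\phi(f_j(s)).
\]
We claim that
\begin{equation}\label{uniform}
 b\to b_\infty\text{ in }L^1(0,2\pi),\text{ and uniformly outside sets of measure }o(\lambda^{-1}).
\end{equation}
In this step constants may depend on $\phi$.

Let $I$ be an interval with $|I|\le1$. Compare \eqref{ext3} with Lemma~\ref{lem:coarse}, applied first to a full period and then to the complement of $I$ in a period. This gives
\begin{equation}\label{slab}
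 \int_0^{2\pi}\!\!\int_{B_1}|\partial_sv|^2\le C,\qquad\int_I\int_{B_1}e^x_{\e'}(v)\le C(|I|\lambda+1).
\end{equation}
Let $J_{2s}v$ and $J_{s1}v$ be the Jacobians in the variables $(x_2,s)$ and $(s,x_1)$. In the sense of distributions, $\partial_sJv+\partial_1J_{2s}v+\partial_2J_{s1}v=0$. Hence
\begin{equation}\label{bprime}
 b'(s)=\frac1\rho\int(\partial_1\phi)(x/\rho)\,J_{2s}v+(\partial_2\phi)(x/\rho)\,J_{s1}v\ dx .
\end{equation}
In particular $\|b'\|_{L^1}\le C\lambda^{3/2}$.

Take $k\in C_c^\infty((0,1))$ with $k\geq0$ and $\int k=1$. Write $k_\ell=\ell^{-1}k(\cdot/\ell)$ and $b_\ell(s_0)=\int b(s)k_\ell(s-s_0)\,ds$. With $\ell_0=\lambda^{-3}$ we get $\|b-b_{\ell_0}\|_{L^1}\le C\lambda^{-3/2}$. So $|b-b_{\ell_0}|\le\lambda^{-1/4}$ outside a set of measure $C\lambda^{-5/4}$. It remains to show that $b_{\ell_0}\to b_\infty$ uniformly.

Fix $\ell\in(0,1)$. Then $b_{\ell_0}(s_0)-b_\ell(s_0)=-\int\theta b'$, where $\theta$ is supported in $I=[s_0,s_0+\ell]$, $|\theta|\le1$ and $|\theta'|\le C\lambda^3$. We estimate the contribution of the first term in \eqref{bprime} by an anisotropic rescaling, as in the product estimate of Sandier and Serfaty \cite{SS}. For fixed $x_1$, consider the planar map
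\[
 (x_2,z)\mapsto v\big(x_1,x_2,(\ell\lambda)^{1/2}z\big).
\]
The integral of the Jacobian is unchanged by this substitution. By \eqref{slab}, the energy of this map on the relevant set, integrated in $x_1$, is at most
\[
 C(\ell\lambda)^{-1/2}(\ell\lambda+1)+C(\ell\lambda)^{1/2}\le C(\ell\lambda)^{1/2}.
\]
The test function is bounded by $C/\rho$, and its Lipschitz norm is bounded by a power of $\lambda$. We apply Theorem~\ref{thm:JS} and integrate in $x_1$. The second term in \eqref{bprime} is treated in the same way. We find
\[
 \sup_{s_0}|b_{\ell_0}(s_0)-b_\ell(s_0)|\le C\,\frac{(\ell\lambda)^{1/2}}{\rho\lambda}+o(1)=C\sqrt\ell+o(1).
\]
By Step 1, $b_\ell$ converges uniformly to the corresponding average of the continuous function $b_\infty$. Letting $q\to\infty$ and then $\ell\to0$ proves \eqref{uniform}.

\emph{Step 3: localization of the energy.} Fix $\delta\in(0,1)$ and let $\cN'_\delta=\{\min_j|x-\rho f_j(s)|\le\delta\rho\}$. Cover a period by finitely many intervals on each of which every $f_j$ oscillates by less than $\delta/4$. In such an interval pick a point $s_0$. Choose $0\le\phi_j\le1$ equal to $1$ within distance $\delta/4$ of $f_j(s_0)$ and supported within distance $\delta/2$ of it. By \eqref{uniform}, outside a set of $s$ of measure $o(\lambda^{-1})$,
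\[
 \int\phi_j(x/\rho)Jv(x,s)\,dx\ge\pi/2\qquad\text{for all }j.
\]

For such $s$, apply Theorem~\ref{thm:JS} to $\xi=\phi_j(\cdot/\rho)$ with $\nu=1+48\lambda^{-1}\log\lambda$. Then $\e'^{\,(\nu-1)/12\nu}\le C\lambda^{-2}$. If $\mu\le\pi$, the error term is $O(\lambda^{-3/2})$, so $\lfloor\nu\mu/\pi\rfloor\ge1$. In every case $\mu\ge\pi/\nu$. Thus the slice energy on $\spt\xi$ is at least $\pi\lambda-C\log\lambda$.

The $p$ supports are disjoint and lie in $\cN'_\delta$. Summing over $j$, integrating in $s$ and using \eqref{flat}, we get $q^{-1}E_{\e'}(v;\cN'_\delta)\ge2\pi^2p\lambda-C\log\lambda$. By \eqref{ext1},
\begin{equation}\label{local}
 E_{\e'}(v;\R^3\setminus\cN'_\delta)\le Cq\log\lambda\qquad\text{for large }q.
\end{equation}

\emph{Step 4: convergence of the vorticity.} We claim that
\begin{equation}\label{strong}
 \int_0^{2\pi}\sup_\xi\Big|\int\xi\,Jv\,dx-\pi\sum_j\xi(\rho f_j(s))\Big|\,ds=o(\rho),
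\end{equation}
where the supremum is over $\xi\in C_c^\infty(B_2)$ with $|\nabla\xi|\le2$. Let $A=\sup|f|+1$ and $\zeta=\xi-\xi(0)\chi_0$, so that $\zeta(0)=0$. Decompose
\[
 \xi=\xi(0)\chi_0+\rho\,\zeta_1(x/\rho)+\zeta_2,\qquad\zeta_1(z)=\rho^{-1}\zeta(\rho z)\chi_1(z/A).
\]
The functions $\zeta_1$ and $\zeta_2$ are bounded in $C^{0,1}$, uniformly in $\xi$.

The first term contributes $O(\lambda^{-1}\log\lambda)=o(\rho)$, by \eqref{ext2}. The support of $\zeta_2$ avoids $\cN'_{1/2}$. By Theorem~\ref{thm:JS} and \eqref{local}, it also contributes $O(\lambda^{-1}\log\lambda)$.

The functions $\zeta_1$ are supported in $B_{2A}$. Given $\sigma>0$, each of them is therefore within $\sigma$, in the supremum norm, of one of finitely many fixed functions $\phi\in C_c^\infty(B_{3A})$. By \eqref{uniform} these $\phi$ contribute $o(\rho)$. By Theorem~\ref{thm:JS} and \eqref{ext3}, the differences $\zeta_1-\phi$ contribute at most $C\sigma\rho+o(\rho)$. This proves \eqref{strong}.

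\emph{Step 5: recentering.} Let $t'=1+\rho\operatorname{Re}m/q$. The map
\[
 g\colon(x,s)\mapsto(t'x+\rho m,\ s-s_1)
\]
is a similarity of ratio $t'\to1$. It sends $T_1$ into the interior of $T_2$. By \eqref{limit}, \eqref{strong} and a change of variables, $D(v\circ g)\to0$. Also $g(\cN_\delta)\supset\cN'_{\delta/2}$ for large $q$, so \eqref{local} gives the second part of \eqref{barrier}. The last two assertions of the proposition follow from the end of Step 1.
\end{proof}

\section{Existence of the travelling knots}\label{sec:exist}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
\emph{Step 1: minimization.} Let $\mathcal A$ be the set of reversible $u\in\cE_q$ such that $D(u(t\,\cdot))\le\delta_0$ for some $t$ with $|t-1|\le\kappa$. The functional $D$ is a supremum of pairings of the Jacobian with smooth test functions $\xi(x,s)$, up to additive constants. It is therefore lower semicontinuous under weak convergence in $H^1_{\rm loc}$. By the direct method and Lemma~\ref{lem:test}, for each $L\ge10q$ the functional $\mathcal F_L$ has a minimizer $u_L$ in $\mathcal A$, and
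\begin{equation}\label{min}
 \mathcal F_L(u_L)\le q(\fe+o(1)).
\end{equation}

Let $t_L$ minimize $D(u_L(t\,\cdot))$ over $|t-1|\le\kappa$, and put $v_L=u_L(t_L\,\cdot)$. Proposition~\ref{prop:barrier} applies to every sequence of these maps with $q\to\infty$. The maps are reversible, so the minimality of $t_L$ gives $D(v_L)\to0$. We may then take $g$ to be the identity. Thus, uniformly in $L$,
\begin{equation}\label{vL}
 t_L\to1,\qquad D(v_L)\to0,\qquad E_\e(v_L;\R^3\setminus\cN_\delta)=O(q\log\lambda)\quad\text{for every }\delta\in(0,1).
\end{equation}

For large $q$ the constraint is therefore inactive. Hence $u_L$ is critical for $\mathcal F_L$ with respect to compactly supported variations which are reversible and $q$-fold symmetric. The functional is invariant under the finite group generated by these symmetries. By averaging, $u_L$ is critical with respect to all compactly supported variations, so that
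\begin{equation}\label{EL}
 \Delta u_L+\e^{-2}(1-|u_L|^2)u_L=ic_LW_L\cdot\nabla u_L,\qquad c_L=-\frac{2\lambda}qN'\big(P_L(u_L)-P_0\big).
\end{equation}

\emph{Step 2: the vortex set.} Fix $\delta\in(0,1)$. By \eqref{EL}, the last part of Lemma~\ref{lem:ext} applies to $v_L$. So for large $q$ we have $|v_L|\ge1-\delta$ on $\{|x|\ge3\}$, and the degree on $|x|=3$ is $p$.

Let $y\in T_3\setminus\cN_\delta$ and $R=\delta\rho/8$. The ball $B(y,R)$ avoids $\cN_{\delta/2}$, and its $q$ rotated copies are disjoint. By \eqref{vL} it carries energy $O(\log\lambda)=o(R\lambda)$. Theorem~\ref{thm:BOS} gives $|v_L(y)|\ge1-\delta$.

The degree of $v_L$ on the circle $|x-\rho f^*_j(s)|=\delta\rho$ is independent of $s$. It is also independent of $j$, because the shift $s\mapsto s+2\pi$ permutes the strands cyclically. These $p$ degrees add up to $p$, so each equals $1$.

\emph{Step 3: the speed.} By \eqref{min} and \eqref{coarse}, $E_\e(u_L)=(1+o(1))2\pi^2pq\lambda$ and $P_L(u_L)=(1+o(1))P_0$. Let $V$ be the potential part of $E_\e(u_L)$. Comparing \eqref{ext1} with \eqref{coarse} for $\tilde\e=2\e/t_L$ gives $V=O(q\log\lambda)$.

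For $\sigma$ near $1$ the map $u_L(\cdot/\sigma)$ lies in $\mathcal A$. Its energy is $\sigma(E_\e(u_L)-V)+\sigma^3V$, and $P_L(u_L(\cdot/\sigma))=\sigma^2P_{L/\sigma}(u_L)$. By Lemma~\ref{lem:flux}(ii), the derivative of $P_{L/\sigma}(u_L)$ at $\sigma=1$ is $o(1)$. Minimality in $\sigma$ therefore gives
\[
 E_\e(u_L)+2V=c_L\big(2P_L(u_L)+o(1)\big).
\]
Hence $c_L=(1+o(1))\lambda/q$, uniformly in $L$.

\emph{Step 4: the limit $L\to\infty$.} Fix $(q,\e)$. By \eqref{EL}, the energy bound and elliptic regularity, a subsequence of $u_L$ converges in $C^\infty_{\rm loc}$ to a solution $U\in\cE_q$ of \eqref{TW}, with $c_L\to c$ and $t_L\to t$. The conclusions of Step 2 and the asymptotics of the speed pass to the limit, and $D(U(t\,\cdot))=o(1)$. We have $E_\e(U)\le\liminf E_\e(u_L)$, and \eqref{coarse} gives the matching lower bound. This proves (i) and (ii).

By Lemma~\ref{lem:flux}(iii), $P_L(u_L)=t_L^2P_0+O(q\lambda)$ and $P(U)=t^2P_0+O(q\lambda)$. With \eqref{min} we conclude that
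\begin{equation}\label{FU}
 d(U)=o(1),\qquad\mathcal F(U)\le q(\fe+o(1)).
\end{equation}

\emph{Step 5: the zero set is knotted.} Let $p$ and $q$ be coprime, so that $\cN=t\cN_{1/2}$ is a solid torus. The solution $U$ is real analytic. Its zero set $Z$ is therefore a compact triangulable subset of the interior of $\cN$, and it is a deformation retract of a neighborhood $Z'\subset\cN$.

For a small regular value $z$, the level set $U^{-1}(z)$ is a $1$-cycle in $Z'$. By (ii), its intersection number with a meridian disc is $\pm1$. Hence $H_1(Z)\to H_1(\cN)$ is onto, and $Z$ contains a tame simple closed curve with nonzero winding number in $\cN$. By Schubert's inequality \cite{Sch}, the genus of this curve is at least that of the core of $\cN$, which is $(p-1)(q-1)/2$.
\end{proof}

\section{Stability of the knots}\label{sec:stable}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
The first assertion is contained in \eqref{FU}. Fix $\delta\in(0,\delta_0)$. We claim that there are $\eta>0$ and $q_0$ such that, for $q\ge q_0$, every $w\in\cE_q$ with
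\begin{equation}\label{claim}
 d(w)<\delta_0,\qquad\mathcal F(w)\le q(\fe+3\eta)
\end{equation}
satisfies \eqref{stable}, with $w$ in place of $u(\tau)$, for some similarity $g$.

Otherwise there is a sequence of counterexamples with $\eta\to0$ and $q\to\infty$. Vertical translations and rotations about the axis preserve $\mathcal F$. We may thus assume that $D(w(t\,\cdot))\le\delta_0$ for some $t$ with $|t-1|\le\kappa$. For each member of the sequence choose $L\ge10q$ so large that $\mathcal F_L(w)\le\mathcal F(w)+1$. Then $v=w(t\,\cdot)$ satisfies \eqref{H}. Since $\log\lambda=o(\rho\lambda)$, Proposition~\ref{prop:barrier} gives \eqref{stable} along a subsequence. This contradiction proves the claim.

Now let $u_0$ satisfy \eqref{data}. After increasing $q_0$, \eqref{FU} and $|N'|\le1$ give $\mathcal F(u_0)\le q(\fe+3\eta)$. By \cite{Ge}, the solution is global and unique, its energy is conserved, and $\nabla u\in C(\R;L^2)$. Uniqueness shows that $u(\tau)\in\cE_q$. The momentum is conserved as well, so $\mathcal F(u(\tau))=\mathcal F(u_0)$.

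For fixed $(q,\e)$ and all similarities $g$,
\[
 |D(w\circ g)-D(\tilde w\circ g)|\le C_{q,\e}\|\nabla w-\nabla\tilde w\|_{L^2}\big(\|\nabla w\|_{L^2}+\|\nabla\tilde w\|_{L^2}\big).
\]
Hence $\tau\mapsto d(u(\tau))$ is continuous. By the claim, it takes no value in $(\delta,\delta_0)$. It is less than $\delta_0$ at $\tau=0$, and therefore at all times. So $u(\tau)$ satisfies \eqref{claim}, and hence \eqref{stable}, for every $\tau\in\R$.
\end{proof}

\end{document}
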